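\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{url}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{cor}[theorem]{\bf Corollary}
\newtheorem{conj}[theorem]{\bf Conjecture}
\newtheorem{problem}[theorem]{\bf Problem}
\newtheorem{claim}[theorem]{\bf Claim}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fill}{Fill}

\title{The Tur\'an number of cycles with many chords}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A problem going back to Chen, Erd\H{o}s and Staton in 1996 asks whether a linear number of edges forces a cycle with at least as many chords as vertices. We show that the answer is negative. We also show that $O(n\log\log n)$ edges do force such a cycle in an $n$-vertex graph, which improves the earlier bound $O(n\log^8 n)$ and confirms a conjecture of Dragani\'c and Gir\~ao. The upper bound is obtained from a stationary random walk and from switchings in auxiliary graphs, and the lower bound from a recursive random construction.
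\end{abstract}

\section{Introduction}

A \emph{chord} of a cycle $C$ in a graph $G$ is an edge of $G$ which joins two vertices of $C$ and is not an edge of $C$. Let $f(n)$ be the largest number of edges in an $n$-vertex graph in which every cycle has fewer chords than vertices. Equivalently, $f(n)$ is the Tur\'an number of the family of Hamiltonian graphs with average degree at least $4$.

Chen, Erd\H{o}s and Staton \cite{CES} proved in 1996 that $f(n)=O(n^{3/2})$. The following question has been open since then. It appears as Problem 642 in the collection of Erd\H{o}s problems \cite{Bloom}.

\begin{problem}\label{prob}
Is it true that $f(n)=O(n)$?
\end{problem}

The best upper bound that we know of was found by analysing random walks in almost regular expanders.

\begin{theorem}[Dragani\'c, Methuku, Munh\'a Correia, Sudakov \cite{DMMS}]\label{dmms}
We have $f(n)=O(n\log^8 n)$.
\end{theorem}

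More recently, Dragani\'c and Gir\~ao \cite{DG} showed that a large constant minimum degree already gives, for some $\ell\geq 4$, a cycle of length $\ell$ with $\ell/(\log \ell)^{O(1)}$ chords. They expected that the logarithmic factor can be removed. As a first step they suggested the case of regular graphs, and they made the following conjecture.

\begin{conj}[Dragani\'c, Gir\~ao {\cite[Conjecture 5.1]{DG}}]\label{dgconj}
There is a constant $c$ such that every $n$-vertex graph with average degree at least $c\log\log n$ contains, for some $\ell\geq 4$, a cycle of length $\ell$ with at least $\ell/2$ chords.
\end{conj}

We settle both Problem \ref{prob} and Conjecture \ref{dgconj}. We begin with regular graphs, where the number of chords can be made asymptotically as large as the degree allows. Throughout, $|C|$ denotes the length of the cycle $C$.

\begin{theorem}\label{regular}
For every $\eps>0$ there exists $d_0$ such that every $d$-regular graph with $d\geq d_0$ contains a cycle $C$ whose vertex set spans at least $(1-\eps)\frac{d}{2}|C|$ edges.
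\end{theorem}

Note that $d_0$ does not depend on the number of vertices. Combining Theorem \ref{regular} with a theorem of Janzer and Sudakov \cite{JS} on regular subgraphs, we obtain a strong form of Conjecture \ref{dgconj}, and with it an improvement of Theorem \ref{dmms}.

\begin{cor}\label{upper}
For every $\lambda>0$ there exists $c$ such that every graph with $n\geq 3$ vertices and average degree at least $c\log\log n$ contains a cycle $C$ with at least $\lambda|C|$ chords. In particular, $$f(n)=O(n\log\log n).$$
\end{cor}

Our main result is that without regularity no constant degree is enough, however small a linear number of chords we ask for.

\begin{theorem}\label{main}
For every positive integer $k$ and every $\eps>0$ there exists a bipartite graph with minimum degree at least $k$ in which every cycle $C$ has at most $\eps|C|$ chords.
\end{theorem}

Taking disjoint copies of these graphs, we see that $f(n)/n\to\infty$. Hence the answer to Problem \ref{prob} is negative, and the bound of Dragani\'c and Gir\~ao cannot be made linear in $\ell$.

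All three statements are proved in Section \ref{sectionproofs}. Section \ref{sectionremarks} contains some questions which remain open.

One step of the upper bound, Lemma \ref{start}, adapts the random walk used by Grzesik, Janzer and Nagy \cite{GJN} for blow-ups of trees. They pass to a dense auxiliary graph whose vertices are sets of vertices of the host graph. They then embed by a random walk started from the stationary distribution, so that they control the distribution of every step. We improve a family of disjoint cycles in two stages. A stationary random walk on an auxiliary digraph finds switchings which destroy more short cycles than they create, and this yields an almost spanning family of fairly long cycles. After that, an auxiliary graph whose vertices are segments of the cycles allows us to merge them, scale by scale, at a summable cost.

The proof of Theorem \ref{main} is independent of this. As in the construction of Pyber, R\"odl and Szemer\'edi \cite{PRS}, we join a large set randomly to a sequence of rapidly shrinking sets. A cycle can gain many chords only from those sets which are small compared with its length. We schedule the random steps so that the vertices adjacent to these small sets are sparse on every cycle. The schedule is a recursion of bounded depth, in the spirit of the augmented trees of Alon, Kostochka, Reiniger, West and Zhu \cite{AKRWZ}.

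\section{The proofs}\label{sectionproofs}

For a set $U$ of vertices of a graph, $e(U)$ is the number of edges with both ends in $U$. Thus a cycle $C$ has $e(V(C))-|C|$ chords. The number of vertices of a path $P$ is denoted by $|P|$. An \emph{$s$-packing} is a family of vertex-disjoint cycles, each of length at least $s$. We write $V(\mathcal{C})$ for the set of vertices covered by a packing $\mathcal{C}$.

The only external result we need is the following.

\begin{theorem}[Janzer, Sudakov \cite{JS}]\label{js}
For every positive integer $d$ there exists $c$ such that every graph with $n\geq 3$ vertices and average degree at least $c\log\log n$ contains a $d$-regular subgraph.
\end{theorem}

Our first lemma provides the starting point for Theorem \ref{regular}. A bound which would serve equally well follows from the work of Vishnoi \cite{Vishnoi}, who used estimates for permanents. We give a direct proof by a random walk.

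\begin{lemma}\label{start}
Let $s\geq 3$ and $d\geq 1$ be integers and let $G$ be a $d$-regular graph on $n$ vertices. Then $G$ has an $s$-packing which covers all but at most $s2^sn/d$ vertices.
\end{lemma}

\begin{proof}
Call a permutation $\pi$ of $V(G)$ \emph{admissible} if $x\pi(x)\in E(G)$ for every $x$. Such permutations exist by Hall's theorem. Call an orbit \emph{short} if it has fewer than $s$ elements. Fix an admissible $\pi$ with as few short orbits as possible, and let $W$ be the union of its short orbits. The other orbits form an $s$-packing, so it suffices to show that $|W|\leq s2^sn/d$.

Let $\mathcal{D}$ be the auxiliary digraph on $V(G)$ in which $xy$ is an arc whenever $x\pi(y)\in E(G)$. It has a loop at every vertex, and all its in-degrees and out-degrees equal $d$. Hence the uniform distribution is stationary for the random walk on $\mathcal{D}$.

Let $Z$ be a directed cycle of $\mathcal{D}$, possibly a loop. Put $\pi_Z(x)=\pi(y)$ if $xy$ is an arc of $Z$, and $\pi_Z(x)=\pi(x)$ if $x\notin V(Z)$. Then $\pi_Z$ is an admissible permutation, and the orbits which avoid $V(Z)$ are the same for $\pi$ and $\pi_Z$. Let $h(Z)$ be the number of short orbits of $\pi_Z$ which meet $V(Z)$. At least $|V(Z)\cap W|/s$ short orbits of $\pi$ meet $V(Z)$, so the choice of $\pi$ gives
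\begin{equation}\label{eqmin}
h(Z)\geq \frac{|V(Z)\cap W|}{s}.
\end{equation}

Let $x_0,x_1,\ldots,x_N$ be the random walk on $\mathcal{D}$, with $x_0$ uniformly distributed. Step $t$ is the step from $x_t$ to $x_{t+1}$. We erase cycles from the walk as they appear. More precisely, let $P_0$ consist of $x_0$ alone. If $x_{t+1}$ is not on $P_t$, append it to get $P_{t+1}$. Otherwise the arc $x_tx_{t+1}$ closes a directed cycle with a final part of $P_t$. We record this cycle, and let $P_{t+1}$ be the initial part of $P_t$ ending at $x_{t+1}$.

Let $Z_1,\ldots,Z_q$ be the recorded cycles. Each step gives an arc of exactly one of them, except for the fewer than $n$ steps which remain in $P_N$. By stationarity $\mathbb{P}(x_t\in W)=|W|/n$ for every $t$, and so
\begin{equation}\label{eqstat}
\mathbb{E}\sum_{i=1}^q|V(Z_i)\cap W|\geq \frac{N|W|}{n}-n.
\end{equation}

A \emph{$t$-move} takes a vertex $u$ either to $\pi(u)$, or to $\pi(u')$ where $uu'$ is an arc of $P_t$. Let $R_t$ be the set of vertices from which $x_t$ can be reached by at most $s-2$ such moves. Every vertex is the result of at most two $t$-moves, so $|R_t|<2^s$. Call step $t$ \emph{dangerous} if $\pi(x_{t+1})\in R_t$. The set $R_t$ is determined by $x_0,\ldots,x_t$, so each step is dangerous with probability at most $2^s/d$.

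Consider a short orbit $O$ of $\pi_{Z_i}$ which meets $V(Z_i)$. Among the steps which form $Z_i$ and start in $O$, let step $t$ be the last. The arcs of $Z_i$ given by earlier steps all lie on $P_t$. Following $O$ from $\pi_{Z_i}(x_t)=\pi(x_{t+1})$ back to $x_t$, we therefore make $|O|-1\leq s-2$ moves, all of which are $t$-moves. Thus step $t$ is dangerous. Different pairs $(i,O)$ give different steps, whence $\mathbb{E}\sum_i h(Z_i)\leq 2^sN/d$. Together with (\ref{eqmin}) and (\ref{eqstat}) this yields
$$\frac{N|W|}{n}-n\leq \frac{s2^sN}{d}.$$
Dividing by $N$ and letting $N\to\infty$ finishes the proof.
\end{proof}

Next we merge the cycles of this packing.

\begin{proof}[Proof of Theorem \ref{regular}]
We may assume that $\eps<1$. Choose an integer $s_0\geq 8^4$ with $1200/(\eps s_0^{1/4})\leq \eps/10$, and choose $d_0$ with $s_02^{s_0}/d_0\leq \eps/10$. Let $G$ be a $d$-regular graph on $n$ vertices, where $d\geq d_0$. Suppose for a contradiction that
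\begin{equation}\label{eqassume}
e(V(C))<(1-\eps)\frac d2|C| \quad\text{for every cycle } C \text{ of } G.
\end{equation}
For $U\subseteq V(G)$ put
$$\Psi(U)=e(U)-\Big(1-\frac{\eps}{2}\Big)\frac d2|U|,$$
and for a packing $\mathcal{C}$ put $\Psi(\mathcal{C})=\Psi(V(\mathcal{C}))$. Deleting a vertex from $U$ decreases $\Psi(U)$ by at most $d$.

\begin{claim}\label{round}
Let $s\geq s_0$ be an integer and let $\mathcal{C}$ be an $s$-packing. Then there is a $\lceil 3s/2\rceil$-packing $\mathcal{C}'$ with
$$\Psi(\mathcal{C}')\geq \Psi(\mathcal{C})-\frac{102\,dn}{\eps s^{1/4}}.$$
\end{claim}

\begin{proof}
Let $m=\lceil s^{1/4}\rceil$, so that $8\leq m\leq 2s^{1/4}$. Call a cycle \emph{small} if its length is less than $3s/2$. We modify the packing by two operations. Each of them produces an $s$-packing with fewer small cycles.

The first operation applies if some small cycle $C$ of the current packing sends fewer than $\eps d|C|/4$ edges to the other cycles of the packing. In this case we delete $C$. By (\ref{eqassume}) we lose fewer than $(1-\eps/2)\frac d2|C|$ edges, so $\Psi$ does not decrease.

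The second operation applies if the first does not, and the number $p$ of small cycles satisfies
\begin{equation}\label{eqmany}
p>\frac{16m^2n}{\eps s^2}.
\end{equation}
In this case at least $\eps dsp/8$ edges join a small cycle to a different cycle of the packing. As $G$ has maximum degree $d$, these edges contain a matching $M$ with
$$|M|\geq \frac{\eps sp}{16}>\frac{m^2n}{s}.$$

Cut each cycle of the packing into \emph{blocks} of consecutive vertices, each of size at least $s$ and less than $2s$. There are at most $n/s$ blocks, and a small cycle forms a single block. Cut each block as evenly as possible into $m$ \emph{segments} of consecutive vertices, and number them $1,\ldots,m$ along a fixed orientation of the cycle. Every segment has at least $\lfloor s/m\rfloor$ and at most $3s^{3/4}$ vertices.

For each cycle $C$, independently, pick a uniformly random index in $\{1,\ldots,m\}$, and choose the segment with this index in every block of $C$. Let $\mathcal{G}$ be the auxiliary multigraph whose vertices are the chosen segments and whose edges are the edges of $M$ with both ends in chosen segments. An edge of $M$ joins different cycles, so it belongs to $\mathcal{G}$ with probability $1/m^2$. Hence, for some outcome, $\mathcal{G}$ has more than $n/s$ edges. It has at most $n/s$ vertices and no loops, so it contains a cycle $Z$ of some length $z\geq 2$.

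We now switch along $Z$. Let $S$ be a segment on $Z$. The two edges of $Z$ at $S$ end in distinct vertices $u,v\in S$, since $M$ is a matching. Remove the edges and the inner vertices of the subpath of $S$ between $u$ and $v$. Once this is done for every $S$ on $Z$, the affected cycles fall into paths, which we call \emph{pieces}. The ends of the pieces are exactly the ends of the edges of $Z$. Adding these edges therefore joins the pieces into disjoint cycles, and these replace the affected cycles.

Every piece contains $m-1$ whole segments which were not chosen. Its number of vertices is thus at least
$$(m-1)\Big\lfloor \frac sm\Big\rfloor\geq s-\frac sm-m\geq \frac{3s}{4}.$$
No edge of $Z$ joins the two ends of one piece, because these lie on the same old cycle. So every new cycle contains at least two pieces, and is not small.

Every edge of $Z$ has an end on a small cycle, so at least $z/2$ segments of $Z$ lie on small cycles. These cycles are distinct, since a small cycle has only one chosen segment. Hence the second operation reduces the number of small cycles by at least $z/2$, while it uncovers at most $3s^{3/4}z$ vertices.

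Apply the two operations for as long as possible. Initially there are at most $n/s$ small cycles, so all applications of the second operation together uncover at most $6n/s^{1/4}$ vertices. At the end (\ref{eqmany}) fails, so the remaining small cycles cover at most $24m^2n/(\eps s)\leq 96n/(\eps s^{1/2})$ vertices. Deleting them gives the required packing $\mathcal{C}'$.
\end{proof}

We have $\Psi(V(G))=\eps dn/4$. By Lemma \ref{start} and the choice of $d_0$, there is an $s_0$-packing $\mathcal{C}_0$ with $\Psi(\mathcal{C}_0)\geq \eps dn/4-\eps dn/10$. Put $s_{i+1}=\lceil 3s_i/2\rceil$ and apply Claim \ref{round} repeatedly. Since $\sum_{i\geq 0}(2/3)^{i/4}<11$, we get for every $i$ an $s_i$-packing $\mathcal{C}_i$ with
$$\Psi(\mathcal{C}_i)\geq \frac{\eps dn}{4}-\frac{\eps dn}{10}-\frac{1200\,dn}{\eps s_0^{1/4}}\geq \frac{\eps dn}{20}>0.$$
But once $s_i>n$, the packing $\mathcal{C}_i$ is empty and $\Psi(\mathcal{C}_i)=0$. This is a contradiction.
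\end{proof}

\begin{proof}[Proof of Corollary \ref{upper}]
Let $d_0$ be given by Theorem \ref{regular} for $\eps=1/2$, and fix an integer $d\geq \max\{d_0,4(\lambda+1)\}$. If $c$ is large enough, then by Theorem \ref{js} our graph has a $d$-regular subgraph. This subgraph contains a cycle $C$ with at least $d|C|/4-|C|\geq \lambda|C|$ chords.
\end{proof}

It remains to prove Theorem \ref{main}. We need the standard fact that small sets in a sparse random graph span few edges. We state it in a form which does not require independence.

\begin{lemma}\label{sparse}
For all $L\geq 1$ and $\eta>0$ there exists $\delta=\delta(L,\eta)>0$ with the following property. Let $H$ be a random graph on a fixed set of at most $2n$ vertices. Suppose that, for every $q$, any $q$ given pairs are all edges of $H$ with probability at most $(L/n)^q$. Then, with probability tending to $1$ as $n\to\infty$, every set $U$ of at most $\delta n$ vertices satisfies $e(U)\leq (1+\eta)|U|$.
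\end{lemma}

\begin{proof}
Choose $\delta$ with $12L(2L\delta)^\eta\leq 1/2$. In particular, $2L\delta\leq 1$. Let $1\leq t\leq \delta n$ and $q=\lfloor(1+\eta)t\rfloor+1$. The probability that some $t$ vertices span at least $q$ edges is at most
$$\binom{2n}{t}\binom{\binom t2}{q}\Big(\frac Ln\Big)^q\leq \Big(\frac{6n}{t}\Big)^t\Big(\frac{2Lt}{n}\Big)^q\leq \bigg(12L\Big(\frac{2Lt}{n}\Big)^\eta\bigg)^t.$$
The last expression is at most $2^{-t}$, and it tends to $0$ for each fixed $t$. Hence its sum over $t$ tends to $0$.
\end{proof}

We call a set of vertices \emph{$\rho$-separated} in a graph if any two of its elements are at distance at least $\rho$. Every set is $1$-separated.

\begin{proof}[Proof of Theorem \ref{main}]
Let $d=2k$ and fix an integer $r\geq \max\{2,8d^2/\eps\}$. Define two infinite sequences by $F_1=d$ and
$$\delta_j=\delta(2F_j,\eps/2),\qquad F_{j+1}=\max\{2F_j,\lceil 2r/\delta_j\rceil\},$$
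where $\delta(\cdot,\cdot)$ is taken from Lemma \ref{sparse}. Then
\begin{equation}\label{eqtail}
\sum_{i\geq 1}\frac1{F_i}\leq 1\qquad\text{and}\qquad \sum_{i>j}\frac1{F_i}\leq \frac{\delta_j}{r}\quad\text{for every } j\geq 1.
\end{equation}

We start with the empty graph $G_0$ on a set $A$ of $n$ vertices, and perform a sequence of steps. Their number $J$ will not depend on $n$. We take $n$ to be large and divisible by $F_1,\ldots,F_J$.

In step $j$ we are given a set $T_j\subseteq A$, possibly empty. We add a set $B_j$ of $n/F_j$ new vertices and give each of them $2F_j$ \emph{slots}, so there are $2n$ slots in all. We choose a uniformly random injection from $T_j$ to the slots, and join each vertex of $T_j$ to the owner of its slot. The resulting graph is $G_j$. Each vertex of $A$ will lie in exactly $d$ of the sets $T_j$, so $G_j$ has maximum degree at most $2F_j$.

The sets $T_j$ are supplied by a recursive procedure $\Fill(S,h,\rho)$, where $S\subseteq A$, $0\leq h\leq d$ and $1\leq \rho\leq r$. Its purpose is to give $h$ new neighbours to every vertex of $S$. It works as follows, where $j$ is the number of steps performed before the call.
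\begin{enumerate}[(i)]
\item If $h=0$, do nothing.
\item If $h\geq 1$ and $\rho=r$, perform step $j+1$ with $T_{j+1}=S$, and then call $\Fill(S,h-1,1)$.
\item If $h\geq 1$ and $\rho<r$, split $S$ into $m=(2F_j)^r$ sets $S_1,\ldots,S_m$, possibly empty, each of which is $r$-separated in $G_j$. Then call $\Fill(S_i,h,\rho+1)$ for $i=1,\ldots,m$ in turn.
\end{enumerate}
The whole construction is the call $\Fill(A,d,r)$. In particular, $j\geq 1$ whenever (iii) applies. The splitting in (iii) can be done greedily, since fewer than $(2F_j)^r$ other vertices lie within distance $r-1$ of any vertex of $G_j$.

The procedure terminates, by induction on the pair $(h,r-\rho)$ in lexicographic order. The same induction shows that all steps performed during $\Fill(S,h,\rho)$ use subsets of $S$, and that every vertex of $S$ is used exactly $h$ times. The pattern of calls depends neither on $n$ nor on the random choices. So $J$ is indeed a constant. Let $G=G_J$.

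\begin{claim}\label{separated}
Whenever $\Fill(S,h,\rho)$ is called, $S$ is $\rho$-separated in the current graph. In particular, $T_j$ is $r$-separated in $G_{j-1}$ for every $j$.
\end{claim}

\begin{proof}
This is clear for the initial call and for the calls made by (ii). Suppose that it holds for a call which follows (iii), and consider the moment at which $\Fill(S_i,h,\rho+1)$ is called. All neighbours of the vertices added since the splitting lie in $S_1\cup\dots\cup S_{i-1}$.

Take a path in the current graph between distinct vertices $x,y\in S_i$. If it lies in $G_j$, then its length is at least $r\geq \rho+1$. Otherwise, its first vertex outside $G_j$ is preceded by a vertex $x'\in S\setminus S_i$. The part of the path from $x$ to $x'$ lies in $G_j$ and joins two distinct vertices of $S$. This part has length at least $\rho$, so the whole path has length at least $\rho+1$.
\end{proof}

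The steps form a rooted tree in a natural way. Step $j$ is a \emph{descendant} of step $i$, and $i$ is an \emph{ancestor} of $j$, if $j$ is performed during the call of type (ii) which performs $i$. Every step counts as its own ancestor and descendant. The following properties are immediate from the procedure.
\begin{enumerate}[(a)]
\item The root is step $1$, we have $T_1=A$, and every path from the root to a leaf consists of $d$ steps.
\item The descendants of $i$ form an interval of integers which begins with $i$.
\item If $i$ is not a leaf, then the sets $T_c$, where $c$ ranges over the children of $i$, partition $T_i$.
\end{enumerate}

For $1\leq j\leq J$, let $L_j$ be the set of vertices in $A$ which have a neighbour in $B_j\cup\dots\cup B_J$. The point of the schedule is that these vertices are sparse along the paths of $G_j$.

\begin{claim}\label{rare}
Every path $P$ in $G_j$ contains at most $2d(|P|/r+1)$ vertices of $L_j$.
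\end{claim}

\begin{proof}
Let $a\in L_j$. By (a) and (c), the steps at which $a$ gains a neighbour form a path $Q$ from the root to a leaf. Let $i$ be the last step of $Q$ which is an ancestor of $j$. Then $a\in T_i$.

We first show that $a$ gains no neighbour in steps $i+1,\ldots,j$. This is trivial if $i=j$. If $i<j$, then all steps of $Q$ after $i$ are descendants of a child of $i$ which is not an ancestor of $j$. By (b), they lie in an interval which does not contain $j$. One of them is at least $j$, because $a\in L_j$. Hence all of them are greater than $j$, as required.

It follows that exactly one edge of $G_j$ at $a$ lies outside $G_{i-1}$. So if $a$ is an inner vertex of $P$, then at least one of the two edges of $P$ at $a$ belongs to $G_{i-1}$. In this case $i\neq 1$, since $G_0$ has no edges.

Now fix an ancestor $i\neq 1$ of $j$ and one of the two directions along $P$. Call a vertex $a\in T_i$ on $P$ \emph{marked} if the edge of $P$ which leaves $a$ in this direction belongs to $G_{i-1}$. Suppose that $a$ is marked and that $a'$ is the next vertex of $T_i$ on $P$ in this direction. By (b) and (c), all neighbours of the vertices in $B_i\cup\dots\cup B_j$ lie in $T_i$. Thus $P$ can leave $G_{i-1}$ only from a vertex of $T_i$, and the subpath from $a$ to $a'$ lies in $G_{i-1}$. By Claim \ref{separated}, its length is at least $r$. Consequently at most $|P|/r+1$ vertices are marked.

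There are two directions and at most $d-1$ choices for $i$. Every inner vertex of $P$ in $L_j$ is marked for one of these choices. Allowing for the two ends of $P$, we get at most $2(d-1)(|P|/r+1)+2\leq 2d(|P|/r+1)$ vertices of $L_j$.
\end{proof}

We next check that Lemma \ref{sparse} applies to each $G_j$. By (\ref{eqtail}), this graph has at most $2n$ vertices. Condition on everything before step $i$, and take $q$ pairs between $A$ and $B_i$. They can all become edges only if their ends in $A$ are distinct elements of $T_i$. Reveal the slots of these ends one at a time. At least $n$ slots are always free, so all $q$ pairs become edges with probability at most $(2F_i/n)^q$. Multiplying over $i\leq j$, we see that $G_j$ satisfies the hypothesis of the lemma with $L=2F_j$.

Since $J$ is a constant, for large $n$ we can fix an outcome such that, for every $1\leq j\leq J$,
\begin{equation}\label{eqsparse}
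\text{every set of } t\leq \delta_jn \text{ vertices spans at most } (1+\eps/2)t \text{ edges of } G_j.
\end{equation}
We may also assume that $\delta_jn\geq r$ for all $1\leq j\leq J$.

Let $C$ be a cycle of length $t$ in $G$. If $t\leq \delta_Jn$, then by (\ref{eqsparse}) it has at most $\eps t/2$ chords. Otherwise, let $j$ be the least index with $t>\delta_jn$. Then $V(C)$ spans at most $(1+\eps/2)t$ edges of $G_{j-1}$. This follows from (\ref{eqsparse}) if $j\geq 2$, and it is trivial if $j=1$.

By (\ref{eqtail}), the set $B_{j+1}\cup\dots\cup B_J$ has at most $\delta_jn/r<t/r$ elements. Delete these from $C$, or delete one edge of $C$ if it contains none of them. As $t/r>1$, we are left with at most $t/r$ disjoint paths in $G_j$, and they cover $V(C)\cap A$. Applying Claim \ref{rare} to each of them gives
$$|V(C)\cap L_j|\leq 2d\Big(\frac tr+\frac tr\Big)=\frac{4dt}{r}.$$
Every edge of $G$ outside $G_{j-1}$ has an end in $L_j$, and every vertex of $L_j$ has degree $d$. Therefore
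$$e(V(C))\leq \Big(1+\frac\eps2\Big)t+\frac{4d^2t}{r}\leq (1+\eps)t,$$
and $C$ has at most $\eps t$ chords.

Finally, $G$ is bipartite, and it has $dn=2kn$ edges and at most $2n$ vertices. Hence it has a subgraph with minimum degree at least $k$. Passing to a subgraph creates no new chords, so this subgraph is as required.
\end{proof}

\section{Concluding remarks and open problems}\label{sectionremarks}

We have shown that $f(n)/n$ tends to infinity and is $O(\log\log n)$, but we have not determined its order of growth. The depth of the recursion in the proof of Theorem \ref{main} grows with $k$, and the size estimates it gives are of Ackermann type. The resulting lower bound on $f(n)/n$ therefore grows extremely slowly. We expect the truth to be closer to the lower bound. Below, $\log^*$ denotes the iterated logarithm.

\begin{conj}\label{conjstar}
We have $f(n)=O(n\log^* n)$.
\end{conj}

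This cannot be proved by passing to a regular subgraph. Indeed, Pyber, R\"odl and Szemer\'edi \cite{PRS} constructed graphs with $\Omega(n\log\log n)$ edges and no $d$-regular subgraph for any $d\geq 3$.

It is also natural to ask for a directed version of Theorem \ref{regular}. Does every digraph in which all in-degrees and out-degrees equal $d$ contain a directed cycle $C$ whose vertex set spans $\Omega(d|C|)$ arcs? The proof of Lemma \ref{start} works unchanged for such digraphs. The proof of Claim \ref{round} does not, since a switching may reverse some of the pieces.

\end{document}
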